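\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{lem}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{cor}[definition]{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\setlist[enumerate]{label=(\alph*)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Fock}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
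\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\DD}{\mathrm{D}}
\newcommand{\db}{\bar\partial}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\eb}{\bar\epsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\onorm}[1]{\lVert #1\rVert_{\mathrm{op}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Beyond Bogoliubov Dynamics in the Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the time evolution of a Bose gas of density $\rho$ with pair potential $\rho^{-1}v$ in a periodic box of arbitrary size. We prove that perturbation theory around the Bogoliubov dynamics is asymptotic to every order in $1/\rho$, with remainders that are bounded independently of the volume. In particular, the thermodynamic limit can be taken first. We obtain complete expansions of the one-particle reduced density matrix and of the characteristic functions of the local fields. We also construct an approximate state whose error, measured by a relative entropy per unit volume, is smaller than any prescribed power of $1/\rho$. It is a norm approximation whenever the volume is polynomial in $\rho$. The results hold in every dimension, for inhomogeneous condensates, and for smooth short-range potentials of either sign.
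\end{abstract}

\noindent\textbf{MSC class:} 35Q40, 35Q55, 81V73, 82C10

\section{Introduction}

Let $N$ bosons move on the torus $\Lambda=(\R/L\Z)^d$, $d\geq1$, $L\geq2$, at density $\rho=N/|\Lambda|\geq1$. Their dynamics is generated by
\begin{equation}\label{HN}
H^N=\sum_{j=1}^N(-\Delta_j)+\lambda\sum_{1\leq i<j\leq N}v(x_i-x_j)\,,\qquad \lambda:=\frac1\rho\,.
\end{equation}
The potential $v$ is fixed, so each particle interacts weakly with about $\rho$ others, whatever the size of the box.

For fixed $L$, the limit $\rho\to\infty$ is the mean-field limit. The condensate then follows the Hartree equation, and the excitations follow the Bogoliubov dynamics \cite{Hepp,GMM,LNS}. Bo{\ss}mann, Petrat, Pickl and Soffer \cite{BPPS} constructed all higher corrections in the mean-field regime on $\R^d$. They showed that the wave function and the reduced densities can be computed to any order from finitely many $N$-independent equations.

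In the mean-field limit, however, the range of the force is comparable to the size of the gas. Bogoliubov theory was designed for a macroscopic gas, where $L\to\infty$ at fixed $\rho$. Two difficulties arise there. First, the cubic correction to the Bogoliubov Hamiltonian has size $(|\Lambda|/\rho)^{1/2}$, so a power series for the wave function is not uniform in the volume. Second, a sufficiently large box contains regions where the density fluctuates by an amount of order $\rho$. No expansion is valid in these regions, and one has to show that they do not spoil the rest of the gas.
\medskip

We prove that the expansion nevertheless holds to all orders in every volume. Let $\varphi(t)$ be a solution of the Hartree equation with bounded derivatives and $\norm{\varphi(t)}_2^2=|\Lambda|$. Let $\Psi^N(t)$ be the evolution of the product state built from $\varphi(0)$, and let $\gamma^{(1)}_{\Psi^N(t)}$ be its one-particle density matrix, with trace $N$. Theorem~\ref{thm:RDM} states that, for every $a$ and on bounded time intervals,
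\begin{equation}\label{intro:RDM}
\Tr\Big|\frac1N\gamma^{(1)}_{\Psi^N(t)}-\frac1{|\Lambda|}\sum_{j=0}^a\rho^{-j}\gamma^{(1)}_j(t)\Big|\leq C_a\big(\rho^{-a-1}+N^{-1/4}\big)\,,
\end{equation}
where $C_a$ depends neither on $L$ nor on $\rho$. For coherent initial data, the term $N^{-1/4}$ is absent. The operators $\gamma_j^{(1)}$ do not depend on $\rho$. Each is obtained from the Hartree and Bogoliubov evolutions by solving finitely many linear equations.

For instance, suppose that the interaction is switched on in a homogeneous condensate. Then the fraction of condensed particles in the thermodynamic limit is
\begin{equation}\label{intro:depletion}
1-\frac1\rho\int_{\R^d}\frac{\widehat v(p)^2\sin^2(\Omega_pt)}{\Omega_p^2}\frac{\dd p}{(2\pi)^d}-\sum_{j=2}^a\frac{c_j(t)}{\rho^j}+\mathcal O(\rho^{-a-1})\,,\qquad \Omega_p^2=|p|^4+2\widehat v(p)|p|^2\,,
\end{equation}
in the sense that every limit point has this expansion (Corollary~\ref{cor:TL}).

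Theorem~\ref{thm:Weyl} gives the corresponding expansion for the characteristic functions of the local fields. Theorem~\ref{thm:state} approximates the state itself by the exponential of a sum of local terms. The relative entropy per unit volume of the two associated measures on phase space is $\mathcal O(\rho^{-a})$. The approximation holds in norm if $|\Lambda|$ is bounded by any fixed power of $\rho$.
\medskip

The proof is based on a Gronwall estimate for
\begin{equation}\label{intro:M}
\cM(t)=\int_\Lambda\big\|\big(\sqrt\lambda\,a_x-\theta_x(t)\big)\Psi(t)\big\|^2\dd x\,.
\end{equation}
Here $\Psi(t)$ is represented as a function of a classical field $u$, and $\theta_x$ is a multiplication operator. Where $u$ is close to $\varphi(t)$, the function $\theta_x$ is the logarithmic derivative of a formal solution of high order. Where $u$ is large, $\theta_x$ vanishes. There, $\cM$ simply counts particles, and the particle number is conserved however strong the forces are. The transition between the two regimes uses strictly local norms of negative Sobolev order. As a result, the error terms grow only linearly in the local number of particles. The proof uses neither conservation of energy nor a bound on the speed of propagation.
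\medskip

Let us describe the closest earlier work. Expansions to all orders in the mean-field limit are due to Ginibre and Velo \cite{GV}; see also \cite{PP,BPaPS,BPPS} and the Edgeworth expansion in \cite{BP}. The dynamics in large volumes was studied by Deckert, Fr\"ohlich, Pickl and Pizzo \cite{DFPP}. Petrat, Pickl and Soffer \cite{PPS} derived the Bogoliubov evolution under the condition $|\Lambda|^3\ll\rho$. The volume is also tied to the density in the work of Chen and Hott \cite{CH} on collision terms and in that of Lampart, Pickl and Spruck \cite{LPS} on impurities. In the iterated limit considered here, the Hartree equation was derived in \cite{FK,FK2}. We know of no published derivation of the higher orders in that limit.

Several ingredients of our argument are classical. Functionals that count excitations were used in \cite{RS,Pickl}, and Gronwall estimates per unit volume underlie Yau's relative entropy method \cite{Yau}. The exponential ansatz is that of Coester and K\"ummel \cite{CK}. Expansions by repeated Gaussian integration by parts go back to Stein and Barbour \cite{Stein,Barbour}. The new step is the truncated functional \eqref{intro:M} and its stability estimate, Proposition~\ref{prop:stability}.

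\subsection*{Notation}
\begin{itemize}
\item We fix $T>0$ and take $t\in[0,T]$. Constants may depend on $d$, $v$, $T$, the constants in Assumptions~\ref{ass:Hartree} and \ref{ass:data}, the order of the expansion, and a given test function. They never depend on $L$, $\rho$, $t$, the state, or points of $\Lambda$. We write $A\ls B$ if $A\leq CB$ for such a constant.
\item The distance on $\Lambda$ is $|x-y|$. For $\bx=(x_1,\dots,x_m)$, we set $\tau(\bx):=1+\max_{i,j}|x_i-x_j|$.
\item Schwartz functions on $\R^d$ are identified with their periodizations. We write $f_x:=f(\cdot-x)$ for their translates and $\widehat f(p)=\int_{\R^d}f(x)\e^{-\ii px}\dd x$.
\item Spatial derivatives of order $l$ are denoted by $\nabla^l$. The symbols $\partial_y$ and $\db_y$ denote functional derivatives.
\item Operators on $L^2(\Lambda)$ are identified with their kernels, and $\bar A$ has the complex conjugate kernel. Inner products are linear in the second argument.
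\end{itemize}

\section{Preliminaries}

\subsection{Framework}

Let $\Fock$ be the bosonic Fock space over $L^2(\Lambda)$, with annihilation operators $a_x$ and number operator $\cN$. We set $H=\bigoplus_nH^n$, with the same coupling $\lambda=1/\rho\leq1$ in every sector, and $\Psi(t)=\e^{-\ii tH}\Psi(0)$. The one-particle density matrix is $\gamma^{(1)}_\Psi(x,y)=\lr{a_y\Psi,a_x\Psi}$. Let $\cD\subset\Fock$ be the space of vectors with finitely many non-zero components, all of them smooth. It is invariant under the time evolution.

We use the Segal--Bargmann representation \cite{Bargmann}. Let $\mu$ be the law of the random distribution $u$ on $\Lambda$ whose coefficients in the orthonormal Fourier basis are independent, with density $(\pi\lambda)^{-1}\e^{-|z|^2/\lambda}$. It is a probability measure on the Sobolev space $H^{-d}=H^{-d}(\Lambda)$. The formula
\begin{equation}
\Psi(u)=\sum_n(\lambda^nn!)^{-1/2}\int\Psi^{(n)}(x_1,\dots,x_n)\,\bar u_{x_1}\cdots\bar u_{x_n}\dd\bx
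\end{equation}
identifies $\cD$ with a space of polynomials in $\bar u$. It extends to an isometric embedding $\Fock\subset L^2(\mu)$. For normalized $\Psi$, the probability measure $|\Psi|^2\mu$ is the Husimi measure of $\Psi$.

We write the real Fr\'echet derivative of a function of $u$ as $\DD F[\xi]=\int(\xi_y\,\partial_yF+\bar\xi_y\,\db_yF)\dd y$. On $\cD$, the operator $\sqrt\lambda\,a^\dagger_x$ acts as multiplication by $\bar u_x$, and $\sqrt\lambda\,a_x$ acts as
\begin{equation}
\psi_x:=\lambda\db_x\,.
\end{equation}
We also apply $\psi_x$ to functions outside $\Fock$. Its adjoint in $L^2(\mu)$ is $\psi_x^*=\bar u_x-\lambda\partial_x$. More precisely, we use the Gaussian integration by parts formula
\begin{equation}\label{IBP}
\iint u_y\,G_y\dd y\dd\mu=\lambda\iint\db_yG_y\dd y\dd\mu
\end{equation}
and its complex conjugate. They hold for all $C^1$ maps $G:H^{-d}\to H^d$ such that $G$ and $\DD G$ grow at most polynomially, as one sees by expanding in the Fourier basis.

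\subsection{The Hamiltonian as a Differential Operator}

Let $A$ be either $-\Delta$ or multiplication by a smooth real function. Define the derivation
\begin{equation}
X(A)F:=\ii\frac{\mathrm d}{\mathrm ds}F(\e^{\ii sA}u)\Big|_{s=0}=\int\big((A\bar u)_y\,\db_yF-(Au)_y\,\partial_yF\big)\dd y\,.
\end{equation}
On $\cD$, it equals the second quantization $\mathrm d\Gamma(A)$. Hence $H$ coincides on $\cD$ with
\begin{equation}\label{cH}
\cH:=X(-\Delta)+\frac{\lambda}{2|\Lambda|}\sum_{p\in\frac{2\pi}L\Z^d}\widehat v(p)\Big(X\big(\cos(p\,\cdot)\big)^2+X\big(\sin(p\,\cdot)\big)^2\Big)-\frac{\lambda v(0)}2X(1)\,.
\end{equation}
The maps $u\mapsto\e^{\ii sA}u$ preserve $\mu$. Therefore $X(A)$ and $\cH$ are symmetric in $L^2(\mu)$ on smooth functions on $H^{-d-2}$ with polynomially bounded derivatives. For such a function $F$ and $\Psi\in\cD$, the Leibniz rule and the canonical commutation relations give
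\begin{align}
\cH(F\Psi)&=(\cH F)\Psi+F\,H\Psi+\int\big(X(v_z)F\big)\,\bar u_z\,\psi_z\Psi\dd z\,,\label{Leibniz}\\
\psi_xH\Psi&=\cH_x\psi_x\Psi\,,\qquad\cH_x:=\cH-\Delta_x+\lambda X(v_x)\,.\label{comm}
\end{align}
If $S$ is a time-dependent polynomial in $\bar u$, then $(-\ii\partial_t+\cH)\e^{S/\lambda}=\lambda^{-1}\cR(S)\e^{S/\lambda}$, where
\begin{equation}\label{HJ}
\cR(S):=(-\ii\partial_t+\cH)S+\frac12\iint v(y-z)\,(\bar u_y\db_yS)(\bar u_z\db_zS)\dd y\dd z\,.
\end{equation}
The time derivative of a function of $u$ is always taken at fixed $u$.

\subsection{Assumptions}

\begin{definition}
A family of smooth functions $s$ on $\Lambda^m$, depending on $L$ and continuously on $t$ but not on $\rho$, is a local kernel if $|\nabla^ls(\bx)|\leq C_{l,n}\tau(\bx)^{-n}$ for all $l,n\geq0$. We then write $s\in\cK_m$.
\end{definition}

Thus $\cK_1$ consists of the functions that are bounded together with all derivatives. A product of two local kernels with a common variable is local. So is the result of identifying variables, or of integrating out some but not all of them. By Schur's test, a kernel in $\cK_2$ has operator norm $\ls1$.

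\begin{assumption}\label{ass:Hartree}
The potential $v$ is a real, even Schwartz function. The function $\varphi\in\cK_1$ solves the Hartree equation on $[0,T]$,
\begin{equation}
\ii\partial_t\varphi=h\varphi\,,\qquad h:=-\Delta+v*|\varphi|^2\,.
\end{equation}
\end{assumption}

The condition $\varphi\in\cK_1$ holds for every $T$ in the following two cases.
\begin{itemize}
\item The function $\varphi(0)$ is constant, or it is smooth and $\Z^d$-periodic and $L\in\N$. Conservation of the mass per cell then bounds all derivatives of $v*|\varphi|^2$.
\item We have $\widehat v\geq0$, and $\varphi(0)-1$ is bounded in every Sobolev space uniformly in $L$. Conservation of energy then bounds all Sobolev norms of $v*(|\varphi|^2-1)$.
\end{itemize}
In both cases, the bounds on $\varphi$ follow from linear energy estimates.

\begin{assumption}\label{ass:data}
The kernel $k_0\in\cK_2$ is symmetric, and $\onorm{k_0}\leq1-c$ for a constant $c>0$. The initial state $\Psi(0)$ is normalized and lies in the domain of $\cN^{1/2}$.
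\end{assumption}

Let $c_x(t):=a_x-\sqrt\rho\,\varphi(t,x)$ be the field of the excitations. The initial state enters our estimates only through
\begin{equation}\label{nu}
\nu:=\frac1{|\Lambda|}\int\Big\|\Big(c_x(0)-\int k_0(x,y)\,c^\dagger_y(0)\dd y\Big)\Psi(0)\Big\|^2\dd x\,.
\end{equation}
This number vanishes for the quasi-free state with condensate $\sqrt\rho\,\varphi(0)$ and pair kernel $k_0$. For $k_0=0$, that state is coherent, and $\nu$ is the initial number of excitations per unit volume.

Set $K_1(x,y)=v(x-y)\varphi(x)\overline{\varphi(y)}$, $K_2(x,y)=v(x-y)\varphi(x)\varphi(y)$ and $\mathsf h=h+K_1$. Under the Bogoliubov dynamics, the pair kernel solves
\begin{equation}\label{Riccati}
\ii\partial_tk=\mathsf hk+k\bar{\mathsf h}+K_2+k\bar K_2k\,,\qquad k(0)=k_0\,.
\end{equation}
The Bogoliubov two-point functions are
\begin{equation}\label{gamma:alpha}
\gamma:=(1-k\bar k)^{-1}-1\,,\qquad\alpha:=(1+\gamma)k\,.
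\end{equation}
We show in Lemma~\ref{lem:Bog} that $k,\gamma,\alpha\in\cK_2$ and that $\onorm k$ stays away from $1$.

\section{Results: Dynamical Perturbation Theory in Any Volume}

Assumptions~\ref{ass:Hartree} and \ref{ass:data} are in force from now on.

\subsection{Approximation of the State to Any Order}

Let $w:=u-\varphi(t)$. A \emph{local polynomial} $P_\bx$, $\bx\in\Lambda^m$, $m\geq1$, is a finite sum of monomials
\begin{equation}
\lambda^j\int p(\bx,y_1,\dots,y_l)\,w^\sharp_{y_1}\cdots w^\sharp_{y_l}\dd\by\,,\qquad p\in\cK_{m+l}\,,\quad w^\sharp\in\{w,\bar w\}\,.
\end{equation}
Such a monomial has \emph{degree} $l$ and \emph{order} $l+2j$, since $w$ is typically of size $\sqrt\lambda$. A polynomial has order at least $n$ if all its monomials do.

\begin{proposition}\label{prop:formal}
There are symmetric kernels $s_{m,j}\in\cK_m$ with $\partial_ts_{m,j}\in\cK_m$, for $m\geq1$, $j\geq0$, $m+2j\geq3$, which vanish at $t=0$ and have the following property. Set
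\begin{equation}
S_1:=\int\varphi\,\bar w\,,\qquad S_2:=\frac12\int k\,\bar w^{\otimes2}\,,\qquad S_n:=\sum_{m+2j=n}\lambda^j\int s_{m,j}\,\bar w^{\otimes m}\quad(n\geq3)\,.
\end{equation}
Then, for every $M\geq2$, $\db_x\cR(S_1+\dots+S_M)$ is a local polynomial of order at least $M$.
\end{proposition}

The kernels are determined by the linear equations \eqref{s:eq}. The terms $S_n$ with $n\geq3$ are only meaningful where $w$ is small, so we truncate them. Fix $0\leq\eta\in C_c^\infty(\{|x|<\frac12\})$ with $\int\eta=1$. Fix a smooth $\chi:\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. For $\sigma>0$, let
\begin{equation}\label{cutoff}
q_y:=\norm{\eta_yw}_{H^{-d-2}}\,,\qquad\zeta_\sigma(x):=\int\eta_y(x)\,\chi(q_y^2/\sigma^2)\dd y\,,\qquad w^\flat:=\zeta_\sigma w\,.
\end{equation}
If $P$ is a polynomial in $w$ and $\bar w$, we write $P^\flat$ for the same polynomial evaluated at $w^\flat$. The approximate state is
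\begin{equation}\label{Xi}
\Xi(t):=\frac{\e^{\widetilde S/\lambda}}{\norm{\e^{\widetilde S/\lambda}}_{L^2(\mu)}}\,,\qquad\widetilde S:=S_1+S_2+S_3^\flat+\dots+S_M^\flat\,.
\end{equation}
The denominator is finite, since the $S_n^\flat$ are bounded functions and $k$ is a Hilbert--Schmidt operator with $\onorm k<1$.

\begin{theorem}\label{thm:state}
Let $a\in\N$ and $M=a+2$. There are constants $\sigma,C>0$ such that, for all $\rho\geq C$, $L\geq2$ and $t\in[0,T]$,
\begin{equation}\label{thm1}
1-\big|\lr{\Xi(t),\Psi(t)}\big|^2+\int|\Psi(t)|^2\log\frac{|\Psi(t)|^2}{|\Xi(t)|^2}\dd\mu\;\leq\;C\,|\Lambda|\,\big(\rho^{-a}+\nu\big)\,.
\end{equation}
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item Let $\nu=0$. In any volume, \eqref{thm1} bounds the relative entropy per unit volume by $C\rho^{-a}$. If $|\Lambda|\leq\rho^b$, then the projection of $\Xi(t)$ onto $\Fock$ approximates $\Psi(t)$ in norm, up to a phase, with error $C\rho^{(b-a)/2}$. Both $a$ and $b$ are arbitrary.
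\item No stability condition is imposed on $v$, and $\Omega_p$ in \eqref{intro:depletion} may be imaginary.
\item The smoothness of $v$ is essential for our proof, whereas \cite{BPPS} covers bounded potentials. We do not track the dependence on $T$. Initial states with long-range pair correlations, such as the interacting ground state, are not covered.
\end{enumerate}
\end{remark}

\subsection{Perturbation Series for Local Observables}

For a Schwartz function $f$, consider the characteristic function of the excitation field near $x$,
\begin{equation}
\mathcal W(t,x):=\big\langle\Psi(t),\e^{\ii(c(f_x)+c^\dagger(f_x))}\Psi(t)\big\rangle\,,\qquad c(f_x):=\int\overline{f_x(y)}\,c_y(t)\dd y\,.
\end{equation}

\begin{theorem}\label{thm:Weyl}
There are functions $\kappa_j\in\cK_1$, $j\geq0$, determined by $v$, $\varphi$, $k_0$ and $f$, such that for every $a\in\N_0$, $\rho\geq1$, $L\geq2$ and $t\in[0,T]$,
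\begin{equation}\label{thm2}
\frac1{|\Lambda|}\int_\Lambda\,\sup_{|y-x|\leq1}\Big|\mathcal W(t,y)-\exp\Big(\sum_{j=0}^a\rho^{-j/2}\kappa_j(t,y)\Big)\Big|^2\dd x\;\leq\;C_a\big(\rho^{-a-1}+\nu\big)\,.
\end{equation}
The leading term is the prediction of Bogoliubov theory,
\begin{equation}\label{kappa0}
\kappa_0(t,x)=-\tfrac12\norm{f_x}_2^2-\lr{f_x,\gamma f_x}-\Re\lr{f_x,\alpha\bar f_x}\,.
\end{equation}
\end{theorem}

\begin{remark}
For coherent initial data with a $\Z^d$-periodic condensate, the integrand in \eqref{thm2} is periodic. The expansion then holds at every point, uniformly in $L$. For $\nu=0$ and a general condensate, it holds at every point if $|\Lambda|$ is polynomial in $\rho$, as one sees by increasing $a$. For non-periodic data in larger volumes, we only obtain the average \eqref{thm2}. We also do not control moments of the field of degree higher than two uniformly in $L$.
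\end{remark}

\subsection{One-Particle Reduced Density Matrix}

\begin{theorem}\label{thm:RDM}
There are $\varphi_j\in\cK_1$ and $g_j\in\cK_2$, $j\geq0$, determined by $v$, $\varphi$ and $k_0$, with $\varphi_0=\varphi$, $g_0=0$ and $g_1=\gamma$, such that the operators
\begin{equation}
\gamma_j^{(1)}(t):=\sum_{i=0}^j|\varphi_i(t)\rangle\langle\varphi_{j-i}(t)|+g_j(t)
\end{equation}
satisfy the following bounds for every $a\in\N_0$, $\rho\geq1$, $L\geq2$ and $t\in[0,T]$.
\begin{enumerate}
\item For every initial state as in Assumption~\ref{ass:data},
\begin{equation}
\frac1{|\Lambda|}\Tr\Big|\frac1\rho\gamma^{(1)}_{\Psi(t)}-\sum_{j=0}^a\rho^{-j}\gamma^{(1)}_j(t)\Big|\leq C_a\Big(\rho^{-a-1}+\sqrt{\nu/\rho}+\nu/\rho\Big)\,.
\end{equation}
\item Let $k_0=0$, $\norm{\varphi(0)}_2^2=|\Lambda|$ and $N=\rho|\Lambda|\in\N$. Then $\Psi^N(t)=\e^{-\ii tH^N}\big(|\Lambda|^{-1/2}\varphi(0)\big)^{\otimes N}$ satisfies \eqref{intro:RDM}.
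\end{enumerate}
\end{theorem}

Thus, to all orders, the density matrix is the sum of a rank-one operator and a kernel of short range. Since asymptotic expansions are unique, the coefficients for coherent data are those of ordinary perturbation theory at fixed $L$.

\begin{cor}\label{cor:TL}
Let $\varphi(0)=1$ and $k_0=0$. As $L\to\infty$, the kernels $g_j(t,x,y)$ converge locally uniformly to $g_j^\infty(t,x-y)$, where $g_j^\infty(t,\cdot)$ is a Schwartz function and
\begin{equation}\label{g1}
\widehat g_1^{\,\infty}(t,p)=\widehat v(p)^2\,\Omega_p^{-2}\sin^2(\Omega_pt)\,.
\end{equation}
Let $n_p(t)$ be the expected number of particles with momentum $p$ in $\Psi^N(t)$. Then, for every $a\in\N$ and every fixed $\rho\geq1$,
\begin{equation}\label{momentum}
\limsup_{\substack{N\to\infty\\ |\Lambda|=N/\rho}}\;\frac1{|\Lambda|}\sum_{p\neq0}\Big|n_p(t)-\sum_{j=1}^a\rho^{1-j}\,\widehat g_j^{\,\infty}(t,p)\Big|\leq C_a\,\rho^{-a}\,.
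\end{equation}
In particular, every limit point of $n_0(t)/N$ has the expansion \eqref{intro:depletion} with $c_j(t)=g_j^\infty(t,0)$.
\end{cor}

\section{Local Kernels and Quasi-free States}

In this section, we show that the Bogoliubov dynamics preserves locality. The first two lemmas use standard arguments from time-frequency analysis \cite{Groechenig,Jaffard}. We include them to verify the uniformity in $L$.

\begin{lem}\label{lem:linear}
Consider the equation
\begin{equation}
\ii\partial_ts=\sum_{i=1}^m(\pm\Delta_i)s+A(t)s+F
\end{equation}
on $\Lambda^m$, with any choice of signs. Assume that $A(t)$ is a finite sum of operators, each of which acts in one variable, either as multiplication by an element of $\cK_1$ or through a kernel in $\cK_2$. If $s(0),F\in\cK_m$, then there is a unique solution $s\in\cK_m$, and $\partial_ts\in\cK_m$. The same holds for finite systems coupled through $A$, and with $\R^d$ in place of $\Lambda$.
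\end{lem}

\begin{proof}
Regard $s$ as a periodic function on $\R^{dm}$. For $\mathsf z=(Q,P)\in\R^{2dm}$, let $G_{\mathsf z}$ be the normalized Gaussian wave packet with position $Q$, momentum $P$ and unit width. Set
\[
\norm s_{(n)}:=\sup_{\mathsf z}\,\big(\tau(Q)+|P|\big)^n\,|\lr{G_{\mathsf z},s}|\,.
\]
Then $s\in\cK_m$ if and only if $\norm s_{(n)}\leq C_n$ for all $n$. This follows from integration by parts and from the formula $s=(2\pi)^{-dm}\int\lr{G_{\mathsf z},s}G_{\mathsf z}\dd\mathsf z$.

A kernel $K\in\cK_2$ acts on periodic functions like the kernel $K(x,y)\vartheta((x-y)/L)$ on $\R^d$. Here $\vartheta\in C_c^\infty((-\frac34,\frac34)^d)$ is a function whose integer translates sum to one. The new kernel and its derivatives decay rapidly in the Euclidean distance, uniformly in $L$. Hence $\lr{G_{\mathsf z},AG_{\mathsf z'}}$ decays faster than any power of $|\mathsf z-\mathsf z'|$. The matrix elements of the free propagator have Gaussian decay in $|\mathsf z-\Phi_t\mathsf z'|$, where $\Phi_t$ is the free classical flow.

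The weight $\tau(Q)+|P|$ is Lipschitz and at least $1$, and $\Phi_t$ changes it by a bounded factor. Therefore $A$ and the free propagator are bounded in each norm $\norm\cdot_{(n)}$. The Dyson series gives existence, uniqueness and the bounds on $s$. The equation then bounds $\partial_ts$.
\end{proof}

\begin{lem}\label{lem:inverse}
If $K\in\cK_2$ and $\onorm{(1+K)^{-1}}\ls1$, then $(1+K)^{-1}-1\in\cK_2$.
\end{lem}

\begin{proof}
Let $\tau_y$ be multiplication by $\tau(\cdot,y)$. The iterated commutators of $K$ with $\tau_y$ are bounded, by Schur's test. By the Leibniz rule, so are those of $(1+K)^{-1}$. Hence $\onorm{\tau_y^n(1+K)^{-1}\tau_y^{-n}}\leq C_n$, and
\[
\big|\nabla_x^l\nabla_y^{l'}\big(K(1+K)^{-1}K\big)(x,y)\big|\ls\norm{\tau_y^{-n}\nabla_x^lK(x,\cdot)}_2\,\norm{\tau_y^n\nabla_y^{l'}K(\cdot,y)}_2\ls\tau(x,y)^{-n}\,.
\]
Now use $(1+K)^{-1}-1=-K+K(1+K)^{-1}K$.
\end{proof}

\begin{lem}\label{lem:Bog}
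Equation \eqref{Riccati} has a symmetric solution on $[0,T]$, and $\onorm k\leq1-c$ for a constant $c>0$. The kernels $k$, $\partial_tk$, $\gamma$ and $\alpha$ belong to $\cK_2$. Moreover,
\begin{equation}\label{inversion}
w=(1+\gamma)Y+\alpha\bar Y\qquad\text{for}\qquad Y:=w-k\bar w\,.
\end{equation}
\end{lem}

\begin{proof}
For fixed $L$, \eqref{Riccati} is locally solvable in the symmetric Hilbert--Schmidt kernels. The solution can be continued as long as $\onorm k$ stays bounded. While $\onorm k<1$, differentiation of \eqref{gamma:alpha} gives the linear system (cf.\ \cite{NN,BPPS})
\begin{equation}\label{Bog:PDE}
\ii\partial_t\gamma=[\mathsf h,\gamma]+K_2\bar\alpha-\alpha\bar K_2\,,\qquad
\ii\partial_t\alpha=\mathsf h\alpha+\alpha\bar{\mathsf h}+K_2+K_2\bar\gamma+\gamma K_2\,.
\end{equation}
The initial data lie in $\cK_2$ by Lemma~\ref{lem:inverse}. Lemma~\ref{lem:linear}, applied to $(\gamma,\alpha,\bar\gamma,\bar\alpha)$, shows that $\gamma,\alpha\in\cK_2$. Since $\onorm k^2=1-(1+\onorm\gamma)^{-1}$, the solution exists on $[0,T]$ with the stated bound. As $\gamma\geq0$, Lemma~\ref{lem:inverse} gives $k=(1+\gamma)^{-1}\alpha\in\cK_2$. Finally, \eqref{inversion} follows from \eqref{gamma:alpha}.
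\end{proof}

\section{Proofs}

For fixed $L$ and $\rho$, the number $\nu$ depends continuously on $\Psi(0)$ in the graph norm of $\cN^{1/2}$. The left-hand sides in the three theorems are lower semicontinuous in this norm. We may therefore assume that $\Psi(0)\in\cD$. We often omit the argument $t$.

\subsection{Proof of Proposition \ref{prop:formal}}

Let $S=S_1+S'$ with $S'=S_2+\dots+S_M$, and set $\mathfrak n_y:=\varphi(y)\bar w_y+\bar u_y\db_yS'$. Write $\dot S'$ for the time derivative at fixed $w$. Insert $\bar u=\bar\varphi+\bar w$ into \eqref{HJ} and use the Hartree equation. Up to terms independent of $w$, this gives
\begin{equation}\label{HJ:expanded}
\cR(S)=-\ii\dot S'+\int\bar w_y\,(h\,\db S')_y\dd y+\frac12\iint v(y-z)\big(\mathfrak n_y\mathfrak n_z+\lambda\,\bar u_y\bar u_z\,\db_y\db_zS'\big)\dd y\dd z\,.
\end{equation}
There are no terms of order one, and the non-constant terms of order two cancel by \eqref{Riccati}. For $3\leq n\leq M$, the terms of order $n$ are
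\[
-\ii\dot S_n+\int\bar w_y\big((\mathsf h+k\bar K_2)\db S_n\big)_y\dd y+\frac\lambda2\iint\bar K_2(y,z)\,\db_y\db_zS_n\dd y\dd z
\]
plus an expression in $S_2,\dots,S_{n-1}$. Their non-constant part vanishes if, for $m+2j=n$,
\begin{equation}\label{s:eq}
\ii\partial_ts_{m,j}=\sum_{i=1}^m(\mathsf h+k\bar K_2)_i\,s_{m,j}+F_{m,j}\,,\qquad s_{m,j}(0)=0\,.
\end{equation}
Here $F_{m,j}$ is the symmetrized coefficient of $\lambda^j\bar w^{\otimes m}$ in the double integral of \eqref{HJ:expanded}, without the terms containing $s_{m,j}$. It involves only $s_{m+2,j-1}$ and kernels of lower order.

We solve \eqref{s:eq} by induction on $n$ and, for fixed $n$, on $j$. In each term of $F_{m,j}$, the kernels are joined by the factor $v(y-z)$, so $F_{m,j}\in\cK_m$. Lemma~\ref{lem:linear} closes the induction. The remaining non-constant terms of \eqref{HJ:expanded} have order at least $M+1$, and their kernels are local for the same reason.\qed

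\subsection{Auxiliary Estimates}

Fix $M\geq3$ and $S=S_1+\dots+S_M$. For $0<\sigma\leq1$, we define
\begin{equation}\label{theta}
\theta_x^0:=\db_xS=\varphi(x)+(k\bar w)(x)+U_x\,,\qquad\theta_x:=\zeta_{1/\sigma}(x)\,(\theta^0_x)^\flat\,.
\end{equation}
The local polynomial $U$ has order at least two. There are two cutoffs in $\theta$. The polynomial is truncated at the small scale $\sigma$, and the whole expression is switched off at the large scale $1/\sigma$.

We measure the size of $w$ near $x$ as follows. For $R\geq1$, let
\begin{equation}
W_x(y):=\Big(1+\frac{|x-y|}R\Big)^{-d-1}\,,\qquad\norm f_x^2:=\sum_{l=0}^dR^{-2l}\int W_x^{-1}|\nabla^lf|^2\,.
\end{equation}
Let $\norm\cdot_{x,*}$ be the dual norm with respect to the $L^2$ pairing, and set $r_x:=\norm w_{x,*}$. By duality, with constants depending on $R$,
\begin{equation}\label{r:facts}
\norm g_{x,*}^2\leq\int W_x|g|^2\,,\qquad\norm{\eta_yw}_{H^{-d}}+\norm{\eta_y\Delta w}_{H^{-d-2}}\ls r_y\leq\tau(x,y)^{\frac{d+1}2}r_x\,.
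\end{equation}

\begin{lem}\label{lem:contraction}
There are constants $R,c,C>0$ such that, for all sufficiently small $\sigma$ and all $u$ and $x$,
\begin{equation}\label{contraction}
\norm{\theta-\varphi}_{x,*}\leq(1-c)\,r_x+C\lambda\,.
\end{equation}
The same bound holds with $\varphi+k\bar w$ in place of $\theta$.
\end{lem}

\begin{proof}
We decompose
\[
\theta-\varphi=\zeta_{1/\sigma}\,k\,\zeta_\sigma\bar w+g\,,\qquad g:=(\zeta_{1/\sigma}-1)\varphi+\zeta_{1/\sigma}U^\flat\,.
\]
The functions $\zeta$ take values in $[0,1]$, and their spatial derivatives are bounded independently of $\sigma$ and $u$. Hence $\norm{\zeta f}_x\leq(1+C/R)\norm f_x$. Next, we have $|(W_x(z)/W_x(y))^{1/2}-1|\leq CR^{-1}\tau(y,z)^{d+1}$. Since $k\in\cK_2$, Schur's test gives $\norm{\bar kf}_x\leq(\onorm k+C/R)\norm f_x$. In these bounds, $C$ is independent of $R$. By duality and Lemma~\ref{lem:Bog}, we can fix $R$ so that both $k\bar w$ and $\zeta_{1/\sigma}k\zeta_\sigma\bar w$ have norm at most $(1-2c)r_x$.

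To bound $g$, note that $|1-\zeta_{1/\sigma}(z)|^2\leq\sigma^2\int\eta_y(z)q_y^2\dd y$. Moreover,
\begin{equation}\label{wflat}
w^\flat=\int\chi(q_y^2/\sigma^2)\,\eta_yw\dd y\,,
\end{equation}
and the integrand has $H^{-d-2}$ norm at most $\min\{q_y,2\sigma\}$. Each monomial of $U$ contains a factor $\lambda$ or at least two factors $\bar w$. Therefore $|U^\flat_z|\leq C\lambda+C_n\sigma\int\tau(z,y)^{-n}q_y\dd y$. It follows that
\[
\norm g_{x,*}\leq C\lambda+C\sigma Q\,,\qquad Q^2:=\int W_x(y)\,q_y^2\dd y\,,
\]
with $C$ independent of $\sigma$.

Let $h_y\in H^{d+2}$ be the Riesz representative of $\eta_yw$, so that $\norm{h_y}_{H^{d+2}}=q_y$ and $\lr{h_y,\eta_yw}=q_y^2$. The function $f=\int W_x(y)\eta_yh_y\dd y$ satisfies $\lr{f,w}=Q^2$, and $\norm f_x\ls Q$ by the Cauchy--Schwarz inequality. Hence $Q\ls r_x$, and \eqref{contraction} holds for small $\sigma$.
\end{proof}

We now fix $R$ and a sufficiently small $\sigma$, and regard them as constants. For a normalized $\Psi\in\cD$, we write $\E F:=\int F|\Psi|^2\dd\mu$ and
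\begin{equation}
b_x:=\psi_x-\theta_x\,,\qquad B_x:=b_x\Psi\,,\qquad\beta_x:=B_x/\Psi\,,\qquad\cM:=\int\norm{B_x}^2\dd x\,,
\end{equation}
with $\beta_x:=0$ where $\Psi=0$. Errors will be measured by
\begin{equation}
\begin{gathered}
\omega_x:=\min\{r_x,r_x^M\}+\lambda^{M/2}\,,\\
\epsilon(x)^2:=\lambda^M+\int\tau(x,y)^{-d-1}\norm{B_y}^2\dd y\,,\qquad\eb^2:=\lambda^M+\frac{\cM}{|\Lambda|}\,.
\end{gathered}
\end{equation}
Note that $\int\epsilon(x)^2\dd x\ls|\Lambda|\,\eb^2$. Since $\db_y\overline\Psi=0$, formula \eqref{IBP} applied to $G|\Psi|^2$ yields
\begin{equation}\label{SD}
\E\int(u_y-\theta_y-\lambda\db_y)G_y\dd y=\E\int G_y\beta_y\dd y\,.
\end{equation}
A first consequence is that $\cM$ controls the large fluctuations.

\begin{lem}\label{lem:moments}
We have $\E\,\omega_x^2\ls\epsilon(x)^2$. This remains true if $\theta$ is replaced by $\varphi+k\bar w$ in the definition of $B$.
\end{lem}

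\begin{proof}
Write $r^2=r_x^2=\lr{w,\mathsf Cw}$, where $\mathsf C:H^{-d}\to H^d$ is the Riesz map for $\norm\cdot_x$. Then $\norm{\mathsf Cw}_2\leq\norm{\mathsf Cw}_x=r$. The Sobolev inequality on unit balls gives
\[
\Tr\mathsf C=\int\norm{\delta_y}_{x,*}^2\dd y\ls\int W_x\ls1\,.
\]
Let $g(s)=(s/(1+s))^{M-1}$, and apply \eqref{SD} to $G=g(r^2)\,\overline{\mathsf Cw}$. We obtain
\[
\E\big[g(r^2)\lr{\mathsf Cw,u-\theta}\big]=\lambda\,\E\big[g(r^2)\Tr\mathsf C+g'(r^2)\norm{\mathsf Cw}_2^2\big]+\E\big[g(r^2)\lr{\mathsf Cw,\beta}\big]\,.
\]
By \eqref{contraction}, $\Re\lr{\mathsf Cw,u-\theta}\geq cr^2-C\lambda r$. Furthermore, $g\leq1$, $sg'(s)\leq Mg(s)$, and $|\lr{\mathsf Cw,\beta}|^2\leq r^2\int W_x|\beta|^2$. Young's inequality therefore gives
\[
\E\big[g(r^2)r^2\big]\leq C\lambda\,\E\,g(r^2)+C\int W_x(y)\norm{B_y}^2\dd y\,.
\]
Distinguishing the cases $r^2\geq2C\lambda$ and $r^2<2C\lambda$, we find $C\lambda g(r^2)\leq\frac12g(r^2)r^2+C'\lambda^M$. The claim follows because $\min\{r^2,r^{2M}\}\ls g(r^2)r^2$.
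\end{proof}

\begin{definition}
Let $F_\bx$, $\bx\in\Lambda^m$, be a family of smooth functions on $H^{-d}$. It is a local functional of growth $g$ if, for all $p,n\geq0$,
\begin{equation}\label{local}
\big|\DD^pF_\bx(u)[\xi_1,\dots,\xi_p]\big|\leq C_{p,n}\,\tau(\bx,y_1,\dots,y_p)^{-n}(1+r_{x_1})^g
\end{equation}
whenever $\norm{\xi_i}_{H^{-d}}\leq1$ and $\xi_i$ is supported in the ball of radius $\frac12$ around $y_i$. We call it bounded if $g=0$.
\end{definition}

Local polynomials are local functionals whose growth is their degree. If $F_\bx$ is local, then $\partial_yF_\bx$ and $\db_yF_\bx$ are local in $(\bx,y)$, because $\norm{\delta_y}_{H^{-d}}\ls1$. As for kernels, we may multiply local functionals that have a common point, identify points, and integrate out some but not all points. The growths add under multiplication.

\begin{lem}\label{lem:Taylor}
Let $F$ be a local functional of growth $1$. Suppose that, in some neighborhood of $w=0$, it coincides with a local polynomial of order at least $M$. Then $|F_\bx|\leq C_n\tau(\bx)^{-n}\omega_{x_1}$ for all $n$. The neighborhood may depend on $L$.
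\end{lem}

\begin{proof}
For $r:=r_{x_1}\geq1$, this is \eqref{local} with $p=0$. Let $r\leq1$, and let $P$ be the polynomial. Then $|P_\bx|\ls\tau(\bx)^{-n}(r+\sqrt\lambda)^M$. All derivatives of $F-P$ vanish at $w=0$, so Taylor's formula gives
\[
|F_\bx-P_\bx|\leq\sup_{0\leq s\leq1}\big|\DD^M(F_\bx-P_\bx)(\varphi+sw)[w,\dots,w]\big|\,.
\]
Insert $w=\int\eta_yw\dd y$ in each argument. By \eqref{r:facts} and \eqref{local}, the result is at most $C_n\tau(\bx)^{-n}r^M$.
\end{proof}

The time derivative of $\cM$ will involve the two functionals
\begin{equation}\label{DE}
D_{x,z}:=v(x-z)\theta_x+X(v_z)\theta_x\,,\qquad E_x:=(-\ii\partial_t+\cH_x)\theta_x+\int D_{x,z}\,\bar u_z\theta_z\dd z\,.
\end{equation}

\begin{lem}\label{lem:symbols}\leavevmode
\begin{enumerate}
\item If $P$ is a local polynomial, then $P^\flat$ is a bounded local functional. So are $\theta_x$ and $D_{x,z}$, and all spatial derivatives of these three families.
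\item $\big|\int\bar u_xD_{x,z}\dd x\big|\ls1$.
\item $|E_x|\ls\omega_x$ and $|\partial_x\theta_z|+|\db_x\theta_z-\db_z\theta_x|\ls\omega_z$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal X_y\subset H^{-d-2}$ be the subspace of distributions supported in $\operatorname{supp}\eta_y$. By \eqref{theta} and \eqref{wflat}, $\theta_x$ is a finite sum of terms
\begin{equation}\label{star}
\int\eta_{y_0}(x)\,\mathfrak f_{x,\by}(\eta_{y_0}u,\dots,\eta_{y_l}u)\dd y_0\cdots\mathrm dy_l\,.
\end{equation}
Here $\mathfrak f_{x,\by}$ is a polynomial on $\mathcal X_{y_0}\times\dots\times\mathcal X_{y_l}$, multiplied by one cutoff for each argument. It has two properties:
\begin{itemize}
\item[(i)] it vanishes unless all its arguments have norm at most $C$;
\item[(ii)] all its derivatives with respect to $x$ and the arguments are $\mathcal O(\tau(x,y_1,\dots,y_l)^{-n})$, for every $n$.
\end{itemize}
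The same is true of $\partial_t\theta_x$, and of $P^\flat$ if the variable $y_0$ is omitted. A derivative in a direction $\xi$ supported near $y$ acts through $\eta_{y_i}\xi$, which vanishes unless $|y-y_i|\leq1$. Hence all these expressions, and their spatial derivatives, are bounded local functionals.

Let $g$ be smooth and real. Since $\eta_y\,gu=g\,\eta_yu$, the derivation $X(g)$ replaces $\mathfrak f$ by $\xi\mapsto\ii\,\DD\mathfrak f(\xi)[\ii g\xi]$. By (i), this function again satisfies (i) and (ii), with the bounds multiplied by
\[
C\max_i\norm g_{C^{d+2}(\{|\cdot-y_i|\leq1\})}\,.
\]
For $g=v_z$ and its $z$-derivatives, this factor decays rapidly in the distance from $z$ to the points $y_i$. This proves (a). For $g=\cos(p\,\cdot)$ or $\sin(p\,\cdot)$, the factor is $\mathcal O((1+|p|)^{d+2})$, which is compensated by $\widehat v(p)$ in \eqref{cH}.

When a term \eqref{star} is integrated in $x$ against $\bar u_x$ times a smooth function, the new factor appears only in the combination $\eta_{y_0}\bar u$. By (i), this is bounded in $H^{-d-2}$ on the support of $\mathfrak f$. This proves (b). It also shows that the integral in the definition of $E_x$ is a bounded local functional.

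The only remaining term of $E_x$ is $X(-\Delta)\theta_x$. It is obtained by differentiating $\mathfrak f$ in the directions $\ii\,\eta_{y_i}\Delta u\in\mathcal X_{y_i}$. By \eqref{r:facts}, it is a local functional of growth $1$. Hence so is $E_x$.

Near $w=0$, all cutoffs equal one and $\theta_x=\db_xS$. There, $\partial_x\theta_z$ and $\db_x\theta_z-\db_z\theta_x$ vanish. Moreover, differentiating \eqref{HJ} and using \eqref{comm} gives $E_x=\db_x\cR(S)$ there. Part (c) now follows from Proposition~\ref{prop:formal} and Lemma~\ref{lem:Taylor}.
\end{proof}

\subsection{The Stability Estimate}

\begin{proposition}\label{prop:stability}
For $\Psi=\Psi(t)$ and $t\in[0,T]$, we have $\eb(t)^2\ls\lambda^M+\lambda\nu$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We compute the time derivative,
\[
\partial_t\cM=2\Im\int\big\langle B_x,\;b_xH\Psi-\ii(\partial_t\theta_x)\Psi\big\rangle\dd x\,.
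\]
By \eqref{comm}, $b_xH\Psi=\cH_xB_x+\cH_x(\theta_x\Psi)-\theta_xH\Psi$. We apply \eqref{Leibniz} and use $\lambda X(v_x)\Psi=\int v(x-z)\bar u_z\psi_z\Psi\dd z$. After inserting $\psi_z\Psi=\theta_z\Psi+B_z$, we find
\[
b_xH\Psi-\ii(\partial_t\theta_x)\Psi=\cH_xB_x+E_x\Psi+\int D_{x,z}\,\bar u_zB_z\dd z\,.
\]
The operators $\cH$, $\Delta_x$ and $X(v_x)$ are symmetric, so the first term does not contribute. Hence
\begin{equation}\label{dM}
\partial_t\cM=2\Im\int\lr{B_x,E_x\Psi}\dd x+2\Im I\,,\qquad I:=\iint\lr{B_x,\bar u_zD_{x,z}B_z}\dd x\dd z\,.
\end{equation}
By Lemmas~\ref{lem:symbols}(c) and \ref{lem:moments}, the first term is $\mathcal O(|\Lambda|\,\eb^2)$.
\medskip

\noindent\textbf{Step 2.} The factor $\bar u_z$ in $I$ is not controlled by any cutoff. We exchange it for $\bar u_x$. Let
\[
I':=\iint\lr{B_z,\bar u_xD_{x,z}B_z}\dd x\dd z\,.
\]
Then $|I'|\ls\cM$ by Lemma~\ref{lem:symbols}(b). Integrating by parts in $\bar u_z$ and $\bar u_x$, respectively, we obtain
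\begin{equation}\label{exchange}
\begin{aligned}
I-I'=\iint\Big(&\lr{\psi_zB_x-\psi_xB_z,\,D_{x,z}B_z}\\
&+\lambda\lr{B_x,\partial_z(D_{x,z}B_z)}-\lambda\lr{B_z,\partial_x(D_{x,z}B_z)}\Big)\dd x\dd z\,.
\end{aligned}
\end{equation}
The second derivatives of $\Psi$ cancel in the first term. Indeed, since $\partial_y\Psi=0$,
\begin{align*}
\psi_zB_x-\psi_xB_z&=\theta_zB_x-\theta_xB_z+\lambda(\db_x\theta_z-\db_z\theta_x)\Psi\,,\\
\partial_y(D_{x,z}B_z)&=(\partial_yD_{x,z})B_z-D_{x,z}(\partial_y\theta_z)\Psi\,.
\end{align*}
By Lemma~\ref{lem:symbols}(a) and (c), the integrand in \eqref{exchange} is at most
\[
C\tau(x,z)^{-d-1}\big(\norm{B_x}^2+\norm{B_z}^2+\E\,\omega_z^2\big)
\]
in absolute value. Lemma~\ref{lem:moments} gives $|I|\ls|\Lambda|\,\eb^2$. Thus $\partial_t\eb^2\ls\eb^2$, and $\eb(t)\ls\eb(0)$ by Gronwall's lemma.
\medskip

\noindent\textbf{Step 3.} At $t=0$, let $\theta^{\mathrm{in}}=\varphi+k_0\bar w$. By \eqref{nu}, $\int\norm{(\psi_x-\theta_x^{\mathrm{in}})\Psi}^2\dd x=\lambda\nu|\Lambda|$. The second statement of Lemma~\ref{lem:moments} therefore yields $\int\E\,\omega_x^2\dd x\ls|\Lambda|(\lambda^M+\lambda\nu)$. Since $U=0$ at $t=0$, the difference $\theta-\theta^{\mathrm{in}}$ vanishes near $w=0$. It is local of growth $1$, so $|\theta_x-\theta^{\mathrm{in}}_x|\ls\omega_x$ by Lemma~\ref{lem:Taylor}. Hence $\eb(0)^2\ls\lambda^M+\lambda\nu$.
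\end{proof}

\subsection{Proof of Theorem \ref{thm:state}}

We use the Bakry--\'Emery criterion \cite{BE}. It states that a probability density $\e^{-V}$ on $\R^n$ with $\operatorname{Hess}V\geq\varkappa>0$ satisfies
\[
\operatorname{Var}(J)\leq\varkappa^{-1}\int|\nabla J|^2\e^{-V}\,,\qquad\operatorname{Ent}(|J|^2)\leq2\varkappa^{-1}\int|\nabla J|^2\e^{-V}\,.
\]
The $p$-th derivative of the map $\xi\mapsto\chi(\norm\xi^2/\sigma^2)\xi$ on $H^{-d-2}$ is $\mathcal O(\sigma^{1-p})$. By \eqref{wflat} and Schur's test, for $n\geq3$, $\lambda\leq\sigma^2$ and $\xi\in L^2(\Lambda)$,
\[
\big|\DD^2S_n^\flat[\xi,\xi]\big|\leq C\sum_{m+2j=n}\lambda^j\sigma^{m-2}\norm\xi_2^2\leq C\sigma\norm\xi_2^2\,,
\]
with $C$ independent of $\sigma$. Since $\onorm k\leq1-c$, we can choose $\sigma$ so small that $\lambda^{-1}(\norm u_2^2-2\Re\widetilde S)$ has Hessian at least $c/\lambda$ on $L^2(\Lambda)$.

Apply the criterion to $|\Xi|^2\mu$ and $J=\Psi/\Xi$. To justify this, first replace $u$ in $\Psi$ and $\widetilde S$ by its projection onto finitely many Fourier modes. The projection can then be removed by dominated convergence. The normalization and the overlap also converge, because $\e^{2\Re\widetilde S/\lambda}$ stays bounded in $L^p(\mu)$ for some $p>1$.

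The left-hand side of \eqref{thm1} equals $\operatorname{Var}(J)+\operatorname{Ent}(|J|^2)$. It is therefore at most
\[
\frac C\lambda\int\Big(\norm{(\psi_x-\db_x\widetilde S)\Psi}^2+\norm{(\partial_x\widetilde S)\Psi}^2\Big)\dd x\,.
\]
By \eqref{wflat}, each $S_n^\flat$ is the integral over $\Lambda$ of a bounded local functional. Hence $\db_x\widetilde S-\theta_x$ and $\partial_x\widetilde S$ are local of growth $1$. They vanish near $w=0$, so they are $\mathcal O(\omega_x)$ by Lemma~\ref{lem:Taylor}. By Lemma~\ref{lem:moments} and Proposition~\ref{prop:stability}, the last display is at most $C\lambda^{-1}|\Lambda|\,\eb^2\ls|\Lambda|(\lambda^{M-1}+\nu)$.\qed

\subsection{Integration by Parts to Any Order}

For local polynomials $G_{\bx,y}$ and $G'_{\bx,y}$, set
\[
\mathcal L(G,G')_\bx:=\int\Big((u_y-\theta_y^0-\lambda\db_y)G_{\bx,y}+(\bar u_y-\overline{\theta^0_y}-\lambda\partial_y)G'_{\bx,y}\Big)\dd y\,.
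\]
We claim that every local polynomial $P$ has a decomposition
\begin{equation}\label{decomposition}
P=\mm[P]+\mathcal L(G,G')+P^{\mathrm{rem}}\,.
\end{equation}
Here $\mm[P]$ is a local polynomial of degree zero, that is, a polynomial in $\lambda$ whose coefficients are local kernels. The remainder $P^{\mathrm{rem}}$ is a local polynomial of order at least $M$.

To see this, take a monomial of positive degree and apply \eqref{inversion} to its first factor. This writes it as $\int(Y_yG_{\bx,y}+\bar Y_yG'_{\bx,y})\dd y$. Since $Y=u-\theta^0+U$, the monomial equals
\[
\mathcal L(G,G')_\bx+\int\big(U_yG_{\bx,y}+\bar U_yG'_{\bx,y}\big)\dd y+\lambda\int\big(\db_yG_{\bx,y}+\partial_yG'_{\bx,y}\big)\dd y\,.
\]
The first integral has higher order than the monomial. The second has the same order and lower degree. After finitely many steps, we arrive at \eqref{decomposition}.

We record three properties of this procedure. It commutes with derivatives in $\bx$. It does not lower the order, so terms of positive order contribute $\mathcal O(\lambda)$ to $\mm[P]$. Finally, the terms of a given order in $\mm[P]$, $G$ and $G'$ involve only finitely many orders of $P$ and $S$. They do not depend on $M$ once $M$ is large enough.

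\begin{lem}\label{lem:Stein}
Let $F$ be a local functional of growth $1$ that coincides with a local polynomial $P$ near $w=0$. With $G,G'$ from \eqref{decomposition}, define the derivation
\[
\cG^P_\bx:=\int\big(G^\flat_{\bx,y}\,\db_y+(G'_{\bx,y})^\flat\,\partial_y\big)\dd y\,.
\]
There are functions $e_\bx$ of $u$ with $\E|e_\bx|^2\leq C_n\tau(\bx)^{-n}\epsilon(x_1)^2$ such that
\begin{equation}\label{Stein}
\E[JF_\bx]=\mm[P]_\bx\,\E J+\lambda\,\E\big[\cG^P_\bx J\big]+\E[Je_\bx]
\end{equation}
for every bounded smooth function $J$ on $H^{-d}$ with bounded first derivative.
\end{lem}

\begin{proof}
Let $\mathcal L^\flat$ be $\mathcal L(G,G')$ with $\theta^0,G,G'$ replaced by $\theta,G^\flat,(G')^\flat$. By Lemma~\ref{lem:symbols}(a), it is a local functional of growth $1$. Near $w=0$, the functional $F-\mm[P]-\mathcal L^\flat$ equals $P^{\mathrm{rem}}$. It is therefore $\mathcal O(\tau(\bx)^{-n}\omega_{x_1})$ by Lemma~\ref{lem:Taylor}. Now apply \eqref{SD} to $JG^\flat$ and its complex conjugate to $J(G')^\flat$. This gives \eqref{Stein} with
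\[
e_\bx=F_\bx-\mm[P]_\bx-\mathcal L^\flat_\bx+\int\big(G^\flat_{\bx,y}\beta_y+(G'_{\bx,y})^\flat\bar\beta_y\big)\dd y\,.
\]
The bound on $e_\bx$ follows from Lemma~\ref{lem:moments} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Weyl}}

Choose $M$ sufficiently large in terms of $a$. Let $P^{(0)}_x=2\Re\lr{f_x,w}$. For $0\leq s\leq1$, set $J=\exp(\ii s\lambda^{-1/2}P_x^{(0)})$ and $Z(s)=\E J$. Then $Z(1)=\lr{\e^{-\ii c^\dagger(f_x)}\Psi,\e^{\ii c^\dagger(f_x)}\Psi}$, and therefore
\[
\mathcal W(t,x)=\e^{\norm{f_x}_2^2/2}\,Z(1)\,.
\]
Given $P^{(n)}$, with $G,G'$ from \eqref{decomposition}, define the local polynomial
\[
P^{(n+1)}_x:=\int\big(G_{x,y}f_x(y)+G'_{x,y}\overline{f_x(y)}\big)\dd y\,.
\]
Then $\lambda\cG_x^{P^{(n)}}J=\ii s\sqrt\lambda\,(P_x^{(n+1)})^\flat J$. We apply Lemma~\ref{lem:Stein} first to $F=P^{(0)}$ and then to $F=(P^{(n)})^\flat$ for $1\leq n<M$. Since $(P^{(M)})^\flat$ is bounded and $\lambda^{M/2}\leq\epsilon(x)$, we obtain
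\[
Z'(s)=\Pi(s)Z(s)+\mathcal O\big(\lambda^{-1/2}\epsilon(x)\big)\,,\qquad\Pi(s):=\frac{\ii}{\sqrt\lambda}\sum_{n=0}^{M-1}\big(\ii s\sqrt\lambda\big)^n\,\mm[P^{(n)}]_x\,.
\]
As $\mm[P^{(0)}]=\mathcal O(\lambda)$, the function $\Pi$ is a polynomial in $s$ and $\sqrt\lambda$ with coefficients in $\cK_1$. Hence $Z(1)=\exp(\int_0^1\Pi)+\mathcal O(\lambda^{-1/2}\epsilon(x))$.

Define $\kappa_j$ as the coefficient of $\lambda^{j/2}$ in $\frac12\norm{f_x}_2^2+\int_0^1\Pi$. Omitting the terms with $j>a$ costs $\mathcal O(\lambda^{(a+1)/2})$. Since $\epsilon(y)\ls\epsilon(x)$ for $|x-y|\leq1$, the bound \eqref{thm2} follows from Proposition~\ref{prop:stability}. By \eqref{inversion}, the term of order zero in $P^{(1)}_x$ is $2\lr{f_x,(1+\gamma)f_x}+2\Re\lr{f_x,\alpha\bar f_x}$. This gives \eqref{kappa0}.\qed

\subsection{Proof of Theorem \ref{thm:RDM}}

Again, let $M$ be sufficiently large in terms of $a$.
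\medskip

\noindent\textbf{Step 1.} We define the coefficients. Let $\phi:=\mm[\theta^0]$ and $A_{x,x'}:=\cG_x^{\theta^0}\,\overline{\theta_{x'}}$. By Lemma~\ref{lem:symbols}(a), $A$ and its spatial derivatives are bounded local functionals. Near $w=0$, $A$ equals a local polynomial $A^0$. Set
\[
\Gamma:=|\phi\rangle\langle\phi|+\lambda\,\mm[A^0]\,,
\]
and let $\varphi_j$ and $g_j$ be the coefficients of $\lambda^j$ in $\phi$ and $\lambda\mm[A^0]$, respectively.

Clearly $\varphi_0=\varphi$. By \eqref{inversion}, $k\bar w=\gamma Y+\alpha\bar Y$. The term of order zero in $A^0$ is therefore $\alpha\bar k=\gamma$, so $g_1=\gamma$. The Hilbert--Schmidt norm of $(1-\Delta)^{-d}$ is $\mathcal O(|\Lambda|^{1/2})$, and so is that of any kernel in $\cK_2$. Hence kernels in $\cK_2$ have trace norm $\mathcal O(|\Lambda|)$, and
\begin{equation}\label{truncate}
\Tr\Big|\Gamma-\sum_{j=0}^a\lambda^j\gamma_j^{(1)}\Big|\ls|\Lambda|\,\lambda^{a+1}\,.
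\end{equation}

\noindent\textbf{Step 2.} To estimate trace norms, it suffices to test with self-adjoint operators $O$ that have a smooth kernel and satisfy $\onorm O\leq1$. Consider the function
\[
\Theta:=\lr{\theta,O\theta}_{L^2(\Lambda)}-\Tr O\Gamma
\]
of $u$. For $J$ as in Lemma~\ref{lem:Stein}, let $[J]^2:=\sup_u\int(|\partial_yJ|^2+|\db_yJ|^2)\dd y$. We claim that
\begin{equation}\label{tested}
\big|\E[J\Theta]\big|\ls\mathcal E(J):=|\Lambda|\,\eb\,\big(\E|J|^2\big)^{1/2}+\lambda|\Lambda|^{1/2}[J]\,.
\end{equation}
We use the following observation. Let $g$ be a function on $\Lambda^m$, possibly depending on $u$, with $\norm g_2\ls|\Lambda|^{1/2}$. Then Schur's test and the Cauchy--Schwarz inequality give, in the setting of Lemma~\ref{lem:Stein},
\[
\E\int|g(\bx)|\,\big(\lambda|\cG^P_\bx J|+|Je_\bx|\big)\dd\bx\ls\mathcal E(J)\,.
\]
Apply \eqref{Stein} to $F_x=\theta_x$, with $J\,\overline{(O\theta)(x)}$ in place of $J$, and integrate over $x$. Since $\norm{O\theta}_2\ls|\Lambda|^{1/2}$, we find
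\[
\E\big[J\lr{\theta,O\theta}\big]=\E\big[J\lr{\theta,O\phi}\big]+\lambda\,\E\big[J\Tr OA\big]+\mathcal O(\mathcal E(J))\,.
\]
By the complex conjugate of \eqref{Stein}, the first term on the right is $\lr{\phi,O\phi}\E J+\mathcal O(\mathcal E(J))$. For the second term, write $\Tr OA=\Tr\widetilde O(1-\Delta)^dA$. The operator $\widetilde O=O(1-\Delta)^{-d}$ has Hilbert--Schmidt norm $\mathcal O(|\Lambda|^{1/2})$. Applying \eqref{Stein} to $F=(1-\Delta_x)^dA_{x,x'}$ gives
\[
\E[J\Tr OA]=\Tr\big(O\,\mm[A^0]\big)\,\E J+\mathcal O(\mathcal E(J))\,.
\]
This proves \eqref{tested}.
\medskip

\noindent\textbf{Step 3.} Since $\psi_x\Psi=\theta_x\Psi+B_x$ and $\theta$ is bounded,
\[
\lambda\Tr O\gamma^{(1)}_\Psi=\E\lr{\theta,O\theta}+\mathcal O\big(|\Lambda|(\eb+\eb^2)\big)\,.
\]
Part (a) follows from \eqref{tested} with $J=1$, from \eqref{truncate}, and from Proposition~\ref{prop:stability}.
\medskip

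\noindent\textbf{Step 4.} For part (b), we need a concentration estimate. We have $[\Theta]\ls|\Lambda|^{1/2}$ by Schur's test. Choosing $J=\Theta$ in \eqref{tested} therefore gives
\[
\norm{\Theta\Psi}\ls|\Lambda|\,\eb+(\lambda|\Lambda|)^{1/2}=|\Lambda|\big(\eb+N^{-1/2}\big)\,.
\]
Let $F=O\theta$. For every normalized $\Phi\in\cD$ with $N$ particles,
\[
\big\langle\Phi,\big(\lambda\,\mathrm d\Gamma(O)-\Tr O\Gamma\big)\Psi\big\rangle=\int\lr{\psi_x\Phi,(OB)_x}\dd x+\Big\langle\Phi,\int b_x^*F_x\Psi\dd x\Big\rangle+\lr{\Phi,\Theta\Psi}\,.
\]
The first term is at most $|\Lambda|\,\eb$. For the second, we use
\[
[b_x,b_y^*]=\lambda\big(\delta(x-y)-\db_x\bar\theta_y-\partial_y\theta_x\big)\,,\qquad b_yF_x\Psi=F_xB_y+\lambda(\db_yF_x)\Psi\,.
\]
The commutator is the kernel of an operator of norm $\mathcal O(\lambda)$. The kernel $\db_yF_x$ has Hilbert--Schmidt norm $\mathcal O(|\Lambda|^{1/2})$. Hence
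\[
\Big\|\int b_x^*F_x\Psi\dd x\Big\|^2\leq C\lambda|\Lambda|+\iint\norm{b_yF_x\Psi}^2\dd x\dd y\ls\lambda|\Lambda|+|\Lambda|\,\cM\,.
\]
Altogether,
\begin{equation}\label{concentration}
\big|\big\langle\Phi,\big(\lambda\,\mathrm d\Gamma(O)-\Tr O\Gamma\big)\Psi\big\rangle\big|\ls|\Lambda|\big(\eb+N^{-1/2}\big)\,.
\end{equation}

Let $m=\lfloor\min\{\lambda^{-M/2},N^{1/2}\}\rfloor$. We apply \eqref{concentration} to the evolution of the normalized state
\[
\Psi(0)=\bigoplus_n\mathsf c_n\big(|\Lambda|^{-1/2}\varphi(0)\big)^{\otimes n}\,,\qquad\mathsf c_n\propto\max\{0,m-|n-N|\}\,.
\]
For this state,
\[
\lambda\nu=\frac1N\sum_n\big|\sqrt{n+1}\,\mathsf c_{n+1}-\sqrt N\,\mathsf c_n\big|^2\ls\frac1{m^2}+\frac{m^2}{N^2}\ls\frac1{m^2}\,.
\]
Proposition~\ref{prop:stability} gives $\eb(t)\ls m^{-1}$. Now take $\Phi=\Psi^N(t)$. Both $H$ and $\mathrm d\Gamma(O)$ conserve the particle number, so the left-hand side of \eqref{concentration} equals
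\[
\mathsf c_N\,\big|\Tr O\big(\lambda\gamma^{(1)}_{\Psi^N(t)}-\Gamma\big)\big|\,.
\]
Since $\mathsf c_N^{-1}\ls m^{1/2}$, we conclude that
\[
\frac1{|\Lambda|}\Tr\big|\lambda\gamma^{(1)}_{\Psi^N(t)}-\Gamma\big|\ls m^{-1/2}\ls\lambda^{M/4}+N^{-1/4}\,.
\]
Together with \eqref{truncate}, this proves \eqref{intro:RDM}.\qed

\subsection{Proof of Corollary \ref{cor:TL}}

Here $\varphi(t)=\e^{-\ii t\widehat v(0)}$, and all kernels are translation invariant. We regard them as periodic functions on Euclidean space. By the Arzel\`a--Ascoli theorem, the kernels $\gamma$, $\alpha$, $k$ and $s_{m,j}$ converge locally uniformly along subsequences, together with their spatial derivatives. The limits are local kernels on $\R^d$.

Every integral in our construction is dominated by a rapidly decaying function centered at one of the remaining points. The limits therefore satisfy \eqref{Bog:PDE}, $(1+\gamma)k=\alpha$ with $\gamma\geq0$, and \eqref{s:eq} on $\R^d$. By Lemma~\ref{lem:linear}, they are uniquely determined, so the full sequences converge. Each $g_j$ is a finite sum of integrals of products of these kernels and converges as well. Solving \eqref{Bog:PDE} in Fourier space gives \eqref{g1}.

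The functions $\varphi_j$ are constant in space, so they do not contribute to the modes $p\neq0$. The trace norm dominates the sum of the absolute values of the diagonal entries in the Fourier basis. The Fourier coefficients of $g_j$ converge uniformly to $\widehat g_j^{\,\infty}$, with uniform rapid decay. Hence \eqref{momentum} follows from \eqref{intro:RDM}. Finally, $n_0/N=1-(\rho|\Lambda|)^{-1}\sum_{p\neq0}n_p$, and the Riemann sums converge. This gives \eqref{intro:depletion}.\qed

\end{document}
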